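\documentclass{amsart}

\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\M{{\mathcal M}}
\def\O{{\mathcal O}}
\def\G{\Gamma}
\def\p{{\mathfrak p}}
\def\w{\omega}
\def\Sp{{\mathrm{Sp}}}
\def\Mbar{\overline{\M}}

\newcommand\im{\operatorname{im}}
\newcommand\tr{\operatorname{tr}}
\newcommand\End{\operatorname{End}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Normal Closures of Separating Dehn Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the normal closure in a mapping class group of a single Dehn twist on a
separating curve. On a closed surface of genus $g\ge 7$ it always has finite
index in the Johnson kernel. When neither side of the curve has genus one, we
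determine this subgroup exactly. In the remaining case we compute its index up
to a power of $3$.

As an application, we prove that when $g\ge 8$ the quotient of the mapping class
group by a separating twist is not residually finite, with exactly four
exceptions. These quotients are fundamental groups of Zariski open substacks of
the moduli stack of stable curves.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that $S$ is a compact oriented surface of genus $g$ that is closed or
has one boundary component. Denote its mapping class group by $\G_g$ in the
first case and by $\G_{g,1}$ in the second. The Torelli group $T_g$ is the
kernel of the action of $\G_g$ on $H = H_1(S;\Z)$. The {\em Johnson kernel}
$K_g$ is the subgroup generated by the Dehn twists on separating simple closed
curves. Denote by $N_g(h)$ the normal closure of the twist on one separating
curve of genus $h$.\footnote{The genus of a separating curve is the genus of a
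subsurface whose only boundary is the curve. Thus $N_g(h) = N_g(g-h)$.} Define
$T_{g,1}$, $K_{g,1}$ and $N_{g,1}(h)$ in the same way.

A twist on a non-separating curve normally generates $\G_g$. Johnson
\cite{johnson:bp} proved that a genus one bounding pair map normally generates
$T_g$ when $g\ge 3$, and that $K_g = N_g(1)N_g(2)$. This leaves the problem of
identifying the individual groups $N_g(h)$. Morita's invariants
\cite{morita:casson,morita:torelli} give necessary conditions for a mapping
class to lie in $N_g(h)$. To our knowledge it was not known whether $N_g(h)$ has
finite index in $K_g$ when $g$ is large.

The homology of a genus $k$ subsurface with one boundary component is a
symplectic summand $U$ of $H$. Denote its symplectic form by $\w_U\in
\Lambda^2 H$. Morita's work provides homomorphisms
$$
\nu : K_{g,1} \to \Z^2 \quad\text{and}\quad \Phi : K_{g,1} \to \Lambda^2 H
$$
that take the twist on the boundary of the subsurface to
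$\big(k,\binom{k}{2}\big)$ and to $(2k+1)\w_U$, respectively. They are recalled
in Section~\ref{sec:kernel}. Denote the kernel of the intersection pairing
$\tr : \Lambda^2 H \to \Z$ by $\Lambda^2_0 H$.

\begin{bigtheorem}
\label{thm:bordered}
Suppose that $g\ge 5$ and $2\le h\le g-2$. An element $f$ of $K_{g,1}$ lies in
$N_{g,1}(h)$ if and only if
$$
\nu(f) \in \Z\big(h,\tbinom{h}{2}\big) \quad\text{and}\quad
\Phi(f) \equiv 0 \bmod (2h+1).
$$
There is an exact sequence of abelian groups
$$
0 \to \Lambda^2_0 H\otimes \Z/(2h+1) \to K_{g,1}/N_{g,1}(h) \to
\Z^2/\Z\big(h,\tbinom{h}{2}\big) \to 0.
$$
If $g\ge 7$, then $K_{g,1}/N_{g,1}(1)$ is an extension of $\Z$ by a finite
$3$-group.
\end{bigtheorem}

\begin{bigtheorem}
\label{thm:closed}
If $g\ge 5$ and $2\le h\le g-2$, then $K_g/N_g(h)$ is a finite abelian group of
order
$$
\frac{h(g-h)}{\gcd(2,g-1)}\,\gcd(2h+1,g+1)^{2g^2-g-1}.
$$
If $g\ge 7$, then $K_g/N_g(1)$ is an extension of a cyclic group of order
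$(g-1)/\gcd(2,g-1)$ by a finite $3$-group.
\end{bigtheorem}

The $3$-group in Theorem~\ref{thm:bordered} is non-trivial
(Remark~\ref{rem:three}). We do not compute its order, and we do not treat
smaller $g$. Since $K_g$ is finitely generated when $g\ge 4$
\cite{ershov-he,cep}, Theorem~\ref{thm:closed} implies that the groups $N_g(h)$
in it are finitely generated.

The closest earlier result that we know is the description of the normal closure
of a bounding pair map of higher genus by Chen, Chen and Lanier \cite{ccl}, in
which Morita's invariant also appears. Lanier and Margalit
\cite{lanier-margalit} study the mapping classes whose normal closure is all of
$\G_g$. High powers of twists behave very differently from the twists
themselves; see \cite{funar,dhs}.

The group $\G_g/K_g$ is linear, and Theorem~\ref{thm:closed} says that
$\G_g/N_g(h)$ is an extension of it by a finite group. Nonetheless, we have the
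following result.

\begin{bigtheorem}
\label{thm:rf}
Suppose that $g\ge 8$ and $1\le h\le g/2$. The group $\G_g/N_g(h)$ is residually
finite if and only if $h(g-h)$ divides $4g+2$. This happens exactly when $(g,h)$
is one of
$$
(10,3),\quad (17,7),\quad (19,6),\quad (27,5).
$$
\end{bigtheorem}

The proof combines Theorem~\ref{thm:closed} with Deligne's theorem
\cite{deligne} on the universal central extension of $\Sp(H)$, and with the
realization of a multiple of that extension in a subquotient of $\G_g$ by Hain
and Matsumoto \cite{hain-matsumoto}. Nowak \cite{nowak} used the last two
results to show that the quotients of $\G_g$ by the third and later terms of the
lower central series of $T_g$ are not residually finite.

Denote by $\M_g^{h}$ the open substack of $\Mbar_g$ that parametrizes the stable
complex curves each of whose nodes separates the curve into parts of genus $h$
and $g-h$. It is obtained from $\M_g$ by adding an irreducible divisor, whose
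meridian is a separating twist of genus $h$. Its orbifold fundamental group is
therefore $\G_g/N_g(h)$.

\begin{bigcorollary}
If $g\ge 8$, $1\le h\le g/2$, and $(g,h)$ is not one of the four pairs above,
then the fundamental group of $\M_g^h$ is not residually finite. \qed
\end{bigcorollary}

The main step in the proof of Theorem~\ref{thm:bordered} is a statement about
surface groups (Proposition~\ref{prop:nilpotent}): a quotient on which all
separating twists of one genus act trivially is nilpotent. When $h=1$ this is an
analogue for simple closed curves of Levi's theorem \cite[12.3.6]{robinson} that
$2$-Engel groups are nilpotent. We transfer it to the mapping class group by an
argument of the kind used to prove that congruence kernels are central
\cite{bms}.

\section{Mapping Class Groups of Bordered Surfaces}

Standard facts about mapping class groups can be found in \cite{farb-margalit}.
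We write ${}^xy = xyx^{-1}$ and $[x,y] = xyx^{-1}y^{-1}$, so that $[xy,w] =
{}^x[y,w]\,[x,w]$. The lower central series of a group $G$ is $G = \gamma_1 G
\supseteq \gamma_2 G \supseteq \cdots$.

\subsection{Notation}

Suppose that $Y$ has genus $n\ge 3$ and one boundary component. Its fundamental
group $\pi$, based on the boundary, is free on standard generators
$a_1,b_1,\dots,a_n,b_n$. Set
$$
A_i = \langle a_i,b_i\rangle,\qquad c_i = [a_i,b_i],\qquad
\bar{s} = s^{-1}c_i \text{ for } s\in A_i.
$$
Thus $\bar{a}_i = b_ia_i^{-1}b_i^{-1}$. The mapping class group $\G(Y)$ is the
group of automorphisms of $\pi$ that fix $c_1\cdots c_n$. Denote its Torelli
group by $T(Y)$ and its Johnson kernel by $K(Y)$.

For $I\subseteq\{1,\dots,n\}$, let $c_I$ be the product of the $c_i$, $i\in I$,
in increasing order. It bounds a subsurface $Y_I$ whose fundamental group is
generated by the $A_i$, $i\in I$. The twist on the boundary of
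$Y_{\{1,\dots,k\}}$ conjugates $A_1,\dots,A_k$ by $c_1\cdots c_k$ and fixes the
other generators.

We use the same letters for the generators and their homology classes. A {\em
plane} is a symplectic summand of $H_1(Y)$ of rank $2$. Let $U_i$ be the plane
spanned by $a_i$ and $b_i$, and set $\w_i = a_i\wedge b_i$. The vectors
$a_i+a_j$ and $b_i-b_j$ lie in orthogonal planes of $U_i\oplus U_j$, and
\begin{equation}
\label{eq:omega}
\w_i - \w_j = (a_i+a_j)\wedge(b_i-b_j) + a_i\wedge b_j - a_j\wedge b_i.
\end{equation}
The forms $\w_V$ of the planes $V$ span $\Lambda^2H_1(Y)$, so their differences
span $\Lambda^2_0H_1(Y)$.

\subsection{Some mapping classes}

Set $u = \bar{a}_1a_2$ and $v = c_1a_2$. Each of the following automorphisms of
$A_1\ast A_2$ fixes $c_1c_2 = a_1\bar{a}_1a_2\bar{a}_2$, and thus defines an
element of $\G(Y)$:
\begin{align*}
\rho &: (a_1,b_1,a_2,b_2) \mapsto (b_1^{-1},\ b_1a_1,\ a_2,\ b_2),\\
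\sigma &: (a_1,b_1,a_2,b_2) \mapsto ({}^{c_1}a_2,\ {}^{c_1}b_2,\ a_1,\ b_1),\\
\mu &: (a_1,b_1,a_2,b_2) \mapsto (a_1,\ ub_1,\ {}^{u}a_2,\ b_2u^{-1}),\\
\phi &: (a_1,b_1,a_2,b_2) \mapsto ({}^{v}a_1,\ {}^{v}b_1,\ {}^{v}a_2,\
b_2c_1^{-1}).
\end{align*}
Both $\mu$ and $\phi$ fix $\bar{a}_2$. The class $\phi$ lies in $T(Y)$, and
$\phi^{-1}(c_1) = a_2^{-1}c_1a_2$. The same formulas can be used on any two
consecutive handles.

Since $\sigma^{-1}$ takes $(a_1,b_1)$ to $(a_2,b_2)$, any increasing sequence of
handles can be carried to any other of the same length by a mapping class that
matches up the generators. We use this without comment.

Denote by $\O_i$ the orbit of $a_i$ under the automorphisms of $A_i$ that fix
$c_i$. It contains $a_ib_i^k$ for all $k\in\Z$. Applying $\rho$ and $\rho^3$
shows that it contains $b_i^{-1}$ and $\bar{a}_i$. It is therefore closed under
$s\mapsto\bar{s}$.

The $\G(Y)$-orbit of $c_1$ normally generates $\gamma_2\pi$. Indeed, if $c_1$
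and $\mu(c_1)$ are trivial in a quotient of $\pi$, then so is $[a_1,a_2]$.

\subsection{The Johnson kernel}
\label{sec:kernel}

The group $T(Y)$ is finitely generated \cite{johnson:fg}. Its subgroup $K(Y)$ is
the kernel of the Johnson homomorphism, so that $T(Y)/K(Y)$ is abelian
\cite{johnson:kernel}. The lantern relation implies that $K(Y)$ is normally
generated by the twists on the boundaries of $Y_{\{1\}}$ and $Y_{\{1,2\}}$.

Let $J_k$ be the kernel of the action of $\G(Y)$ on $\pi/\gamma_{k+1}\pi$. Then
$J_1 = T(Y)$, $K(Y)\subseteq J_2$ and $[J_k,J_l]\subseteq J_{k+l}$. For $f\in
K(Y)$, the function $x\mapsto f(x)x^{-1}$ induces the second Johnson
homomorphism
$$
H_1(Y) \to \gamma_3\pi/\gamma_4\pi \subseteq H_1(Y)^{\otimes 3}.
$$
Define $-\Phi(f)$ to be its trace over the first tensor factor. For a twist that
bounds a subsurface of genus $k$ with homology $U$, this map is $x\mapsto
\w_U\otimes x - x\otimes\w_U$ on $U$ and vanishes on $U^\perp$. Its trace is
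$-\w_U-2k\,\w_U$, which gives the value of $\Phi$ stated in the introduction.

Morita \cite{morita:casson,morita:torelli} constructed a homomorphism $d : K(Y)
\to\Z$, the core of the Casson invariant, whose value on this twist is
$4k(k-1)$. The homomorphism $\nu = (\nu_1,\nu_2)$ is defined by
\begin{equation}
\label{eq:nu}
d = 8\nu_2 \quad\text{and}\quad \tr\Phi = 3\nu_1 + 4\nu_2.
\end{equation}
It is invariant under conjugation and takes the two normal generators of $K(Y)$
to a basis of $\Z^2$. So it induces an isomorphism
\begin{equation}
\label{eq:coinv}
K(Y)/[\G(Y),K(Y)] \cong \Z^2.
\end{equation}

\begin{lemma}
\label{lem:support}
Suppose that $r+2\le n$ and that $X$ is the normal closure in $\G(Y)$ of a
subset of $J_k\cap K(Y_{\{1,\dots,r\}})$. Then $[T(Y),X]$ is the normal closure
of a subset of $J_{k+1}\cap K(Y_{\{1,\dots,r+2\}})$.
\end{lemma}

\begin{proof}
The group $T(Y)$ is generated by the $T(Y_I)$ with $|I|=3$. (This is due to
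Putman \cite{putman}; see also \cite{church-putman,cep}.) So $[T(Y),X]$ is the
normal closure of the commutators of elements of these groups with elements of
the given subset. If $I$ is disjoint from $\{1,\dots,r\}$, the two subsurfaces
are disjoint and the commutator is trivial. Otherwise the commutator lies in
$J_{k+1}\cap K(Y_{I\cup\{1,\dots,r\}})$, and a mapping class carries this
subsurface into $Y_{\{1,\dots,r+2\}}$.
\end{proof}

\subsection{Pushing a curve}
\label{sec:push}

Suppose that $Y$ is a subsurface of a larger surface $S$. Suppose that a pair of
pants is attached to $Y$ along $\partial Y$, and that $e$ is one of its two
other boundary curves. Pushing $e$ along loops in $Y$ defines a
$\G(Y)$-equivariant homomorphism from the fundamental group of the unit tangent
bundle of $Y$ to $\G(S)$. It takes the fiber to the twist $\tau_e^{\pm 1}$. A
framing of $Y$ then gives a homomorphism
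$$
L_e : \pi \to \G(S)
$$
with the following properties.
\begin{enumerate}

\item If $x$ is a simple loop, then $L_e(x) \in (\tau_{x'}\tau_x^{-1})^{\pm 1}
\langle\tau_e\rangle$, where $x$, $x'$ and $e$ bound a pair of pants.

\item If $f\in\G(Y)$, then $fL_e(x)f^{-1} \in L_e(f(x))\langle\tau_e\rangle$.

\item If $f\in K(Y)$ or $x\in\gamma_2\pi$, then $fL_e(x)f^{-1} = L_e(f(x))$.

\end{enumerate}
The last holds because the exponent of $\tau_e$ in (2) is additive in $x$, and
vanishes when $x$ is freely homotopic to a loop that misses the support of $f$.
For a separating twist, such loops span $H_1(Y)$.

\section{Quotients of Surface Groups}
\label{sec:quotients}

Denote by $P_h$ the largest quotient of $\pi$ on which all separating twists of
genus $h$ act trivially. The group $\G(Y)$ acts on it. In $P_h$,
\begin{equation}
\label{eq:relation}
c_I \text{ centralizes } A_i \quad\text{whenever } |I|=h \text{ and } i\in I.
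\end{equation}
This section is devoted to the proof of the following result.

\begin{proposition}
\label{prop:nilpotent}
Suppose that $n\ge 4$ and $1\le h<n$.
\begin{enumerate}
\item If $h\ge 2$, then $\gamma_4P_h$ is trivial and the exponent of
$\gamma_3P_h$ divides $2h+1$.
\item The group $\gamma_5P_1$ is trivial and $\gamma_3P_1$ is a finite
$3$-group.
\end{enumerate}
\end{proposition}

We keep the same notation for elements and subgroups of $\pi$ and for their
images in $P_h$. Denote the graded Lie ring of the lower central series of $P_h$
by $\p = \bigoplus\p_k$. It is generated by $\p_1 = H_1(Y)$, and the symplectic
group $\Sp$ of $H_1(Y)$ acts on it. The class of $c_i$ is $\w_i$.

\subsection{The case $h\ge 2$}

Let $Z_i$ be the centralizer of $A_i$ in $P_h$. We claim that
\begin{equation}
\label{eq:ratios}
c_j^{-1}c_k \in Z_i \text{ and } c_jc_k^{-1}\in Z_i
\quad\text{if } i<j<k \text{ or } j<k<i.
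\end{equation}
Compare (\ref{eq:relation}) for the sets $\{1,\dots,h\}$ and
$\{1,\dots,h-1,h+1\}$. This gives $c_h^{-1}c_{h+1}\in Z_1$, and so
$c_2^{-1}c_3\in Z_1$. Applying $\sigma$ on the handles $2,3$ gives
$c_2c_3^{-1}\in Z_1$. Similarly, the sets $\{1,3,\dots,h+1\}$ and
$\{2,\dots,h+1\}$ give $c_1c_2^{-1}\in Z_3$, and applying $\sigma^{-1}$ gives
$c_1^{-1}c_2\in Z_3$. This proves the claim.

Write $a,b,c$ for $a_n,b_n,c_n$, and let $W$ be the subgroup generated by
$A_1,\dots,A_{n-1}$. For $x\in A_n$, set
$$
z(x) = x^{-1}c_jxc_j^{-1}.
$$
By (\ref{eq:ratios}), this does not depend on $j<n$. It satisfies $z(xy) =
y^{-1}z(x)y\,z(y)$.

\begin{lemma}
\label{lem:z}
If $s\in\O_n$, then $z(s)$ commutes with $W$, $c$ and $s$.
\end{lemma}

\begin{proof}
Each assertion need only be proved for one $s$. Apply $\phi^{-1}$, on the
handles $n-1,n$, to the relation $c_{n-1}c_2^{-1}\in Z_1$. This gives
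$a^{-1}c_{n-1}ac_2^{-1}\in Z_1$, so that $z(a)\in Z_1$. If $i\le n-2$, then
$\sigma^{-1}$ on the handles $i,i+1$ fixes $z(a)$, since we may take $j\neq
i,i+1$. It carries $Z_i$ to $Z_{i+1}$. Hence $z(a)$ commutes with $W$.

Choose a set $I$ of $h$ indices that contains $n-1$ and $n$. Then $c_I$ commutes
with $A_{n-1}$ and $A_n$, and thus with $z(a)$. Since $c_I\in Wc$, so does $c$.

Finally, $\mu$ on the handles $n-1,n$ fixes $z(\bar{a})$. So $z(\bar{a})$
commutes with $\mu(b_{n-1}) = \bar{a}_{n-1}ab_{n-1}$. It therefore commutes with
$a$, and with $\bar{a} = a^{-1}c$.
\end{proof}

\begin{lemma}
\label{lem:perp}
If $s\in\O_n$, then $z(s)$ commutes with every element whose intersection number
with $s$ is zero.
\end{lemma}

\begin{proof}
We may take $s=a$. Since $z(b^{-1})$ commutes with $b$, we have $z(b^k) =
z(b^{-1})^{-k}$. Thus
\begin{equation}
\label{eq:abk}
b^{-k}z(a)b^k = z(ab^k)\,z(b^{-1})^k.
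\end{equation}
By Lemma~\ref{lem:z}, the right-hand side commutes with $W$ and $c$. So $z(a)$
commutes with $a$ and with the conjugates of $W$ and of $c = a\cdot{}^ba^{-1}$
by all powers of $b$. These generate the subgroup of elements whose exponent sum
in $b$ is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nilpotent}(1)]
By Lemma~\ref{lem:perp}, the $z(s)$ with $s\in\O_n$ lie in the center of
$\gamma_2P_h$. This is a module over the group ring of $H_1(Y)$. In it, $ab-1$
annihilates $z(ab)$ and $b-1$ annihilates $z(b^{-1})$. So (\ref{eq:abk}) gives
$(ab-1)(b-1)z(a)=0$. All generators except $b$ fix $z(a)$. Hence
$(b-1)^2z(a)=0$, and $z(a)$ lies in the second center of $P_h$.

Let $X$ be the normal closure of the $\G(Y)$-orbit of $z(a)$. Modulo $X$, the
element $c_j$ centralizes $A_i$ when $j<i$. Applying $\sigma^{-1}$ gives the
same for $j>i$, and then (\ref{eq:relation}) gives it for $j=i$. So the orbit of
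$c_1$ is central in $P_h/X$, and $\gamma_3P_h = X$. It follows that $\gamma_5P_h$
is trivial and that $\p_3$ is generated as an $\Sp$-module by the class of
$z(a)$.

The rest of the proof takes place in $\p$. For $x\in U_1\oplus U_2$ now set
$z(x) = [\w_3,x]$. If $V$ is a plane in $U_1\oplus U_2$, then
(\ref{eq:relation}) and (\ref{eq:ratios}) imply that
$$
[\w_V,x] = z(x) \text{ for } x\perp V, \qquad
[\w_V,x] = (1-h)z(x) \text{ for } x\in V.
$$
Suppose that $y\in U_2$, and let $V$ be spanned by $a_1+y$ and $b_1$. Taking
$x=b_1$ gives $[[y,b_1],b_1]=0$, and by symmetry $[[y,b_1],y]=0$. Taking
$x=a_1+y$ then gives $[[b_1,y],a_1] = hz(y)$. Replacing $(a_1,b_1)$ by
$(b_1,-a_1)$ gives $[[y,a_1],b_1] = hz(y)$. The Jacobi identity for $a_1,b_1,y$
now reads $(2h+1)z(y)=0$. So $2h+1$ annihilates $\p_3$ and $\p_4$.

By Lemma~\ref{lem:perp}, $[z(x),y]=0$ when $x$ is primitive and $x\cdot y=0$. So
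there is $\zeta\in\p_4$ such that $[z(x),y] = (x\cdot y)\zeta$ for all $x\in
U_1\oplus U_2$ and $y\in\p_1$. Then
$$
[\w_2,\w_1] = [z(a_1),b_1] + [a_1,z(b_1)] = 2\zeta,
$$
and in the same way $[\w_1,\w_2] = 2\zeta$. Thus $4\zeta=0$. Since $2h+1$ is
odd, $\zeta=0$ and $\p_4=0$.
\end{proof}

\subsection{The group $P_1$ is solvable}

In this subsection we work in $P_1$, and write $a,b,c,A$ for $a_1,b_1,c_1,A_1$.
Let $W$ be the subgroup generated by $A_2,\dots,A_n$. For $s\in A$, set
$$
X(s) = [\langle s\rangle,W].
$$
This subgroup is normalized by $s$ and by $W$. By (\ref{eq:relation}), the
fundamental group of every genus one subsurface with one boundary component has
nilpotent image of class $\le 2$ in $P_1$.

\begin{lemma}
\label{lem:arcs}
The normal closures of $a$ and of $\bar{a}$ in $G = \langle a,\bar{a},W\rangle$
commute with each other. Moreover, $X(\bar{a}) = b^{-1}X(a)b$.
\end{lemma}

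\begin{proof}
Move the base point so that $a$ and $b$ are simple loops in the interior of $Y$
that cross once, at the base point. Cut $Y$ along $a$. The resulting surface $R$
has fundamental group $G$. It has two new boundary circles $\alpha^+$ and
$\alpha^-$, with base points $o^+$ and $o^-$, labeled so that $b$ runs from
$o^+$ to $o^-$. Each path $\xi$ in $R$ from $o^+$ to $o^-$ closes up to a loop
$xb$ with $x\in G$, and every $x\in G$ occurs. Set
$$
p_\xi = {}^{xb}a = {}^x\bar{a}^{-1} \quad\text{and}\quad
q_\xi = {}^{(xb)^{-1}}a = b^{-1}(x^{-1}ax)b.
$$

We claim that every $p_\xi$ lies in the subgroup generated by those for which
$\xi$ is embedded. Suppose that $\xi$ is immersed with $k>0$ transverse double
points. Write $\xi = \xi_1\xi_2\xi_3$, where $\xi_2$ is the loop at the double
point that $\xi$ visits last. Push the other strand through this double point
along $\xi_3$ and across $\alpha^-$. This produces a path $\xi'$ with $k-1$
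double points. It is obtained from $\xi$ by inserting, after $\xi_1$, the loop
that follows $\xi_3$, goes once around $\alpha^-$, and returns. The path $\xi''
= \xi_1\xi_3$ also has fewer than $k$ double points, and
$$
p_{\xi'} = p_{\xi''}^{\pm 1}\,p_\xi\,p_{\xi''}^{\mp 1}.
$$
The claim follows by induction. So the $p_\xi$ with $\xi$ embedded generate the
normal closure of $\bar{a}$ in $G$. By symmetry, the $bq_\xi b^{-1}$ with $\xi$
embedded generate the normal closure of $a$.

If $\xi$ is embedded, then $a$ and $xb$ are simple loops that cross once. They
generate a subgroup of class $\le 2$. So $a$ commutes with $p_\xi$, and $q_\xi =
a^2p_\xi^{-1}$. The first assertion follows. It implies that $X(a) = [\langle
a\rangle,G]$ and $X(\bar{a}) = [\langle\bar{a}\rangle,G]$. Thus $X(\bar{a})$
consists of the words of exponent sum zero in the $p_\xi$ with $\xi$ embedded,
and $b^{-1}X(a)b$ consists of such words in the $q_\xi$. Since $q_\xi =
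a^2p_\xi^{-1}$, these two sets coincide.
\end{proof}

\begin{lemma}
\label{lem:hexagon}
The normal subgroup $[A,W]$ of $P_1$ is nilpotent.
\end{lemma}

\begin{proof}
Set $s_i = \rho^i(a)$. Then $s_0=a$, $s_1 = b^{-1}$, and
$$
s_{i+2} = s_i^{-1}s_{i+1}, \qquad s_{i+3} = \bar{s}_i.
$$
Since $c$ is central in $A$, the indices can be taken modulo $6$. Set $X_i =
X(s_i)$. Lemma~\ref{lem:arcs} implies that $s_{i+3}$ centralizes $X_i$, and that
\begin{equation}
\label{eq:hex1}
[X_i,X_{i+3}] = 1, \qquad {}^{s_{i+1}}X_i = {}^{s_{i+2}}X_i = X_{i+3}.
\end{equation}
In particular, $c = s_is_{i+3}$ acts on $X_i$ as $s_i$ does. So $X_i$ is the
smallest subgroup normalized by $c$ that contains $[s_i,w]$ for all $w\in W$.

We have $[s_{i+2},w] = {}^{s_i^{-1}}[s_{i+1},w]\,[s_i^{-1},w]$. By
(\ref{eq:hex1}), the first factor lies in $X_{i+4}$. After a shift of the
indices, this gives
\begin{equation}
\label{eq:hex2}
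X_i \subseteq \langle X_{i+2},X_{i+4}\rangle.
\end{equation}
So the group $X$ generated by the $X_i$ is generated by any four consecutive
ones.

The normalizer of $X_3$ contains $W$, $c$, ${}^{s_1}W$ and ${}^{s_2}W$. It
therefore contains $X_1$ and $X_2$, as well as $X_0$ and $X_3$. Hence each $X_i$
is normal in $X$. Conjugation by $s_0$ takes $X_3,X_4,X_5,X_0$ to
$X_3,X_1,X_2,X_0$. So $s_0$ normalizes $X$, and so does every $s_i$. It follows
that $X$ is normal in $P_1$ and equals $[A,W]$.

Write iterated commutators with the brackets on the left. We claim that
\begin{equation}
\label{eq:hex3}
[X_0,X_j,X_0,X_j] = 1 \quad\text{for } j = \pm 1,\pm 2.
\end{equation}
Suppose first that $j=\pm 1$. The group $[X_0,X_j]$ is contained in $X_j$, so it
is centralized by $X_{4j}$. Since $X_0\subseteq X_{2j}X_{4j}$, we get
$[X_0,X_j,X_0]\subseteq X_0\cap X_{2j}$. This intersection is centralized by
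$X_{3j}X_{5j}$, which contains $X_j$. This proves (\ref{eq:hex3}) for $j=\pm 1$.
The other two cases follow because $s_0$ normalizes $X_0$, and takes $X_{-2}$ to
$X_1$ and $X_{-1}$ to $X_2$.

By (\ref{eq:hex2}), $\gamma_6X_0$ is contained in the product of the groups
$[X_0,X_j,X_0,X_k,X_0,X_l]$ with $j,k,l\in\{2,-2\}$. Two of $j,k,l$ are equal,
and omitting entries other than the first can only enlarge a commutator of
normal subgroups. So $\gamma_6X_0=1$ by (\ref{eq:hex3}). Thus $X$ is a product
of six nilpotent normal subgroups. It is nilpotent by Fitting's theorem.
\end{proof}

A product of finitely many $\G(Y)$-translates of $[A,W]$ contains $[A_i,A_j]$
for all $i\neq j$. This product is nilpotent, and the quotient of $P_1$ by it
has class $\le 2$. Consequently, $P_1$ is solvable.

\subsection{The group $P_1$ is nilpotent}

A finitely generated solvable group whose finite quotients are all nilpotent is
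nilpotent \cite[15.5.3]{robinson}. Suppose then that $F$ is a non-nilpotent
finite quotient of $P_1$ of least order. It has a unique minimal normal subgroup
$V$, and its Frattini subgroup is trivial. So $V$ is the Fitting subgroup of
$F$, and is a faithful irreducible $F/V$-module. Anything that we prove about
the surjection $P_1\to F$ applies equally to its composite with a mapping class.

By Lemma~\ref{lem:hexagon}, every translate of $[A,W]$ maps into $V$. So $F/V$
has class $\le 2$, and its commutator pairing vanishes on pairs of orthogonal
planes. By (\ref{eq:omega}), all translates of $c_1$ have the same image $\zeta$
in $F/V$. As $\zeta$ is central, we regard it as an element of the field
$\End_F(V)$.

Suppose that $\zeta=1$. Then $F/V$ is abelian, so its non-trivial elements fix
no non-zero vector of $V$. Since $A_1$ centralizes $c_1\in V$, either $c_1$ is
trivial or $A_1\subseteq V$. In both cases $c_1$ is trivial. The same holds for
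its translates, so $F$ is abelian. This is a contradiction.

Suppose that $\zeta\neq 1$. Take $m\in[A_3,A_4]\subseteq V$, and write $V$
additively. For $s\in\O_2$, Lemma~\ref{lem:arcs} gives the relation
$[\bar{s},[s,x]]=1$ in $P_1$ for all $x\in\langle A_3,A_4\rangle$. When
$s=b_2^{-1}$, the class $\phi$ fixes $x$ and takes $s$ to $c_1s$. This relation
and its image under $\phi$ give
$$
(\zeta s^{-1}-1)(s-1)m = 0 \quad\text{and}\quad (s^{-1}-1)(\zeta s-1)m = 0.
$$
Hence, for all $s\in\O_2$,
$$
(s-\zeta)(s-1)m = (s-\zeta^{-1})(s-1)m = 0.
$$
If $\zeta^2\neq 1$, then every $s\in\O_2$ fixes $m$. So does $\zeta = s\bar{s}$,
and thus $m=0$. If $\zeta=-1\neq 1$, then $a_2^2$, $b_2^2$ and $(a_2b_2)^2 =
-a_2^2b_2^2$ all fix $m$, and again $m=0$. So $A_3$ commutes with $A_4$ in $F$.
The same holds for any two handles, so $F$ has class $\le 2$. This contradiction
proves that $P_1$ is nilpotent.

\subsection{The class of $P_1$}

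The following identities hold in the Lie ring $\p$ of $P_1$.
\begin{enumerate}

\item[(a)] The function $[x,[y,w]]$ on $\p_1$ is alternating and is annihilated
by $3$.

\item[(b)] If $U$ is a symplectic summand and $\eta$ lies in the subring
generated by $U^\perp$, then $[x,[x,\eta]]=0$ for all $x\in U$.

\item[(c)] If $U$ and $V$ are orthogonal planes and $\eta$ lies in the subring
generated by $(U\oplus V)^\perp$, then $[\w_U,[x,\eta]] + [x,[\w_U,\eta]] = 0$
for all $x\in V$.

\end{enumerate}
Indeed, $[x,[x,y]]=0$ when $x\cdot y=1$, and for primitive $x$ such $y$ span
$\p_1$. This and the Jacobi identity give (a). Lemma~\ref{lem:arcs} gives (b)
for primitive $x$, which suffices. The Torelli element $\phi$ induces a
derivation of $\p$ of degree one, which takes $b_2$ to $-\w_1$ and annihilates
$(U_1\oplus U_2)^\perp$. Applying it to $[b_2,[b_2,\eta]]=0$ gives (c).

By (a), $\p_k$ is annihilated by $3$ when $k\ge 3$. So
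Proposition~\ref{prop:nilpotent}(2) follows from the next two lemmas, which
imply that $\p_5=0$. Set
$$
\theta = [\w_1,[a_2,a_3]].
$$

\begin{lemma}
The element $\theta$ generates $\p_4$ as an $\Sp$-module.
\end{lemma}

\begin{proof}
Work modulo the submodule generated by $\theta$. By (b) and (c), the elements
$$
[a_1,[b_1,[a_2,a_3]]],\quad [b_1,[a_1,[a_2,a_3]]],\quad
[a_2,[\w_1,a_3]],\quad [a_3,[\w_1,a_2]]
$$
are multiples of $\theta$. By (a), every bracket that involves each of
$a_1,b_1,a_2,a_3$ once therefore vanishes.

For primitive $x\in U_3^\perp$, set $\kappa(x) = [x,[x,[y,a_3]]]$, where $y\in
U_3^\perp$ and $x\cdot y=1$. By (a) and (b), this does not depend on $y$.
Expanding with $y=b_1$ gives $\kappa(a_1\pm a_2) = \kappa(a_1)$. By symmetry,
$\kappa(a_1\pm a_2) = \kappa(\pm a_2) = \pm\kappa(a_2)$. So $\kappa=0$. Together
with (a) and (b), this shows that $[x,[x,[y,w]]]=0$ for all $x,y,w\in\p_1$. Thus
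$[v,[x,[y,w]]]$ is alternating in all four variables. Then $[[v,x],[y,w]] =
2[v,[x,[y,w]]]$ is both symmetric and skew symmetric in the two pairs, so it
vanishes.
\end{proof}

\begin{lemma}
The element $\theta$ is central in $\p$.
\end{lemma}

\begin{proof}
The function $\Psi(v,x,y) = [\w_1,[v,[x,y]]]$ is alternating by (a). Suppose
that $v,x,y$ lie in three different planes $U_i$ with $i>1$. By (c),
$[v,[\w_1,[x,y]]] = -\Psi(v,x,y)$. The Jacobi identity then gives
$[[\w_1,v],[x,y]] = 2\Psi(v,x,y)$. On the other hand, (c) gives
\begin{align*}
[[\w_1,v],[x,y]] &= [y,[x,[\w_1,v]]] - [x,[y,[\w_1,v]]] \\
&= \Psi(y,x,v) - \Psi(x,y,v) = -2\Psi(v,x,y).
\end{align*}
So $\Psi(v,x,y)=0$, and $\theta$ commutes with $U_i$ for all $i\ge 4$.

If $v,x,y,w$ lie in four mutually orthogonal planes, then by (a) and (b) a
transposition of any two of them changes the sign of $[v,[x,[y,w]]]$. As in the
previous proof, $[[v,x],[y,w]]=0$. By (\ref{eq:omega}), $\theta =
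[\w_4,[a_2,a_3]]$. So $\theta$ commutes with $U_1$ as well.

The symplectic map $a_4\mapsto a_4+a_2$, $b_2\mapsto b_2-b_4$ fixes $\theta$, so
$\theta$ commutes with $a_2$. By (b) and (c),
$$
2[b_2,\theta] = -2[b_2,[a_2,[\w_1,a_3]]] = [\w_2,[\w_1,a_3]] =
[a_3,[\w_2,\w_1]].
$$
For distinct $i,j\in\{1,2,4\}$, set $\psi_{ij} = [a_3,[\w_i,\w_j]]$. By
(\ref{eq:omega}) and the first paragraph, $\psi_{ij}$ does not depend on $j$.
Since $\psi_{ij} = -\psi_{ji}$ and there are three indices, $\psi_{ij}=0$. So
$\theta$ commutes with $b_2$. By symmetry it commutes with $a_3$ and $b_3$.
\end{proof}

\section{Proof of Theorem~\ref{thm:bordered}}
\label{sec:proof}

Suppose that $S$ has one boundary component. Suppose either that $g\ge 5$ and
$2\le h\le g-2$, or that $g\ge 7$ and $h=1$. Set $\G = \G_{g,1}$, $T = T_{g,1}$,
$K = K_{g,1}$ and $N = N_{g,1}(h)$. Let $Y$ be the subsurface of $S$ that
carries the first $g-1$ handles, and let $B$ be the subsurface that carries the
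last. Let
$$
L : \pi = \pi_1(Y) \to \G
$$
be the homomorphism of Section~\ref{sec:push} that pushes a non-separating curve
of $B$. By property (3) there, $L$ induces a homomorphism $P_h\to\G/N$.

\subsection{Nilpotence of $T/N$}

\begin{lemma}
\label{lem:generate}
The group $\G$ is generated by $L(\pi)$ and $\G(B)$.
\end{lemma}

\begin{proof}
By property (2), the subgroup $\G'$ that they generate is normalized by $\G(Y)$.
One of Lickorish's generators of $\G$ is the twist on a curve that joins the
last two handles, and all the others lie in $\G(Y)$ or $\G(B)$. By property (1),
that twist lies in $\G'\G(Y)$. So $\G = \G'\G(Y)$, and $\G'$ is normal. Since it
contains a non-separating twist, it equals $\G$.
\end{proof}

\begin{proposition}
\label{prop:central}
If $h\ge 2$, then $[T,K]$ has central image in $\G/N$. If $h=1$, then
$[T,[T,K]]$ has central image in $\G/N$. In both cases, $[\G,K]$ is the normal
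closure of a subset of $L(\gamma_3\pi)$.
\end{proposition}

\begin{proof}
An element $f$ of $K(Y)$ commutes with $\G(B)$, and
$$
[f,L(x)] = L(f(x)x^{-1}) \in L(\gamma_3\pi).
$$
Since $K(Y)$ normally generates $K$, the last assertion follows from
Lemma~\ref{lem:generate}. That lemma also shows that $f$ is central in $\G/N$ if
it acts trivially on $P_h$.

By Lemma~\ref{lem:support}, applied to $S$, the group $[T,K]$ is normally
generated by elements of $J_3\cap K(Y)$ when $g\ge 5$. Applying it once more
shows that $[T,[T,K]]$ is normally generated by elements of $J_4\cap K(Y)$ when
$g\ge 7$. By Proposition~\ref{prop:nilpotent}, the former act trivially on $P_h$
when $h\ge 2$, and the latter act trivially on $P_1$.
\end{proof}

\subsection{The case $h=1$}

Since $T/K$ is abelian, Proposition~\ref{prop:central} shows that $T/N$ is
nilpotent. It is finitely generated. By Propositions~\ref{prop:nilpotent} and
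\ref{prop:central}, the image of $[\G,K]$ in it is generated by elements of
$3$-power order. This image is therefore a finite $3$-group. By
(\ref{eq:coinv}), the quotient of $K/N$ by it is $\Z^2/\Z(1,0)\cong\Z$. This
proves the last assertion of Theorem~\ref{thm:bordered}.

\begin{remark}
\label{rem:three}
The rule $[[x,y],w]\mapsto x\wedge y\wedge w$ defines a map
$\gamma_3\pi_1(S)/\gamma_4\pi_1(S)\to\Lambda^3H\otimes\Z/3$. Combining it with
the second Johnson homomorphism gives a homomorphism $K\to\Lambda^4H\otimes\Z/3$
that takes a separating twist to $\pm\w_U\wedge\w_U$. This vanishes on
$N_{g,1}(1)$ but not on $[\G,K]$. So the $3$-group is non-trivial.
\end{remark}

\subsection{The module $M$}

From now on, suppose that $h\ge 2$. Set
$$
M = K/N[T,K].
$$
This is an $\Sp(H)$-module, which we write additively. Denote the image of
$[\G,K]$ in it by $E$. By Propositions~\ref{prop:nilpotent} and
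\ref{prop:central}, and by (\ref{eq:coinv}),
\begin{equation}
\label{eq:E}
(2h+1)E = 0 \quad\text{and}\quad M/E \cong \Z^2/\Z\big(h,\tbinom{h}{2}\big).
\end{equation}

Suppose that a separating curve bounds a subsurface with homology $U$. Its
stabilizer surjects onto $\Sp(U)\times\Sp(U^\perp)$. So any two such curves lie
in the same $T$-orbit, and the class in $M$ of the twist depends only on $U$.
Denote it by $t(U)$. In particular, $-1\in\Sp(H)$ acts trivially on $M$.

\begin{lemma}
The group $N$ contains $[T,K]$, so that $M = K/N$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:central}, the commutator induces a $\G$-invariant
bimultiplicative pairing from $T\times M$ to the center of $\G/N$. Genus one
bounding pair maps generate $T$. Let $f$ be one of them. There is a mapping
class that acts as $-1$ on $H$ and interchanges the two curves of the bounding
pair. It conjugates $f$ to $f^{-1}$. So the pairing of $f$ with $M$ takes values
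of order at most $2$. By (\ref{eq:E}), it is trivial on $E$. Its value on $t(U)$
thus depends only on the rank of $U$. But $f$ commutes with some separating
twists of genus $1$ and $2$. So the pairing is trivial.
\end{proof}

For orthogonal symplectic summands $U$ and $V$, set
$$
\beta(U,V) = t(U\oplus V) - t(U) - t(V).
$$
The lantern relation says that $\beta$ takes orthogonal direct sums to sums in
each variable.

\begin{lemma}
\label{lem:linear}
For each plane $U$ there is a homomorphism $\beta_U : \Lambda^2U^\perp\to M$
such that $\beta_U(\w_V) = \beta(U,V)$ for all planes $V\subseteq U^\perp$.
\end{lemma}

\begin{proof}
Choose disjoint subsurfaces with homology $U$ and $U^\perp$. Let $e$ be the
boundary of the first, and let $\pi'$ be the fundamental group of the second.
Since $e$ separates, $L_e$ maps $\pi'$ into $T$. So it maps $\gamma_2\pi'$ into
$K$ and $\gamma_3\pi'$ into $[T,K]$, and induces a homomorphism $\lambda :
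\Lambda^2U^\perp\to M$. By properties (1) and (3) of $L_e$, there is a sign and
an integer $j$, both independent of $V$, such that
$$
\pm\lambda(\w_V) = \beta(U,V) + j\,t(U).
$$
Set $\beta_U(\eta) = \pm\lambda(\eta) - j\tr(\eta)\,t(U)$.
\end{proof}

\begin{proposition}
\label{prop:m}
There is a surjective homomorphism $m : \Lambda^2_0H\to E$ such that
$\Phi(m(\eta))\equiv 2\eta \bmod (2h+1)$.
\end{proposition}

Note that $\Phi$ is well defined modulo $2h+1$ on $M$.

\begin{proof}
Write $\beta_k$ for $\beta_{U_k}$. Fix $i\neq j$ and planes $V,V'\subseteq
U_i\oplus U_j$. Let $I$ be a set of $h-1$ indices other than $i$ and $j$, and
let $U_I$ be the sum of the $U_k$, $k\in I$. Subtracting the relation
$t(U_I\oplus V')=0$ from the relation $t(U_I\oplus V)=0$ gives
\begin{equation}
\label{eq:difference}
t(V) - t(V') = -\sum_{k\in I}\beta_k(\w_V-\w_{V'}).
\end{equation}
Since $g-2\ge h$, any two indices $k,k'\notin\{i,j\}$ occur in two such sets $I$
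that differ only by the exchange of $k$ and $k'$. So the restriction of
$\beta_k$ to $\Lambda^2_0(U_i\oplus U_j)$ does not depend on $k\notin\{i,j\}$.

The group $\Lambda^2_0H$ is the sum of its subgroups $\Lambda^2_0(U_i\oplus
U_j)$. The relations between these are generated by
$(\w_i-\w_j)+(\w_j-\w_l)=\w_i-\w_l$, and each such relation is respected by
$\beta_k$ for a fourth index $k$. So there is a homomorphism $m :
\Lambda^2_0H\to M$ that agrees with $\beta_k$ on $\Lambda^2_0U_k^\perp$ for all
$k$. Its image lies in $E$, because $\beta(U_k,V)$ and $\beta(U_k,V')$ are in
the same $\Sp(H)$-orbit. Since
$$
\Phi(\beta(U_k,V)) = 5(\w_k+\w_V) - 3\w_k - 3\w_V = 2(\w_k+\w_V),
$$
we have $\Phi(m(\eta))\equiv 2\eta$.

The group $\Sp(H)$ is generated by the subgroups $\Sp(U_l\oplus U_{l+1})$. Since
$g\ge 5$, for any $i,j,l$ there is an index $k\notin\{i,j,l,l+1\}$. Computing
$m$ with $\beta_k$ shows that $m$ is $\Sp(H)$-equivariant.

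We claim that $\Sp(H)$ acts trivially on $M/\im m$. This module is generated by
$t(U_1)$ and $t(U_1\oplus U_2)$. The only one of the generating subgroups that
moves $U_1$ is $\Sp(U_1\oplus U_2)$, and it fixes $t(U_1)$ modulo $\im m$ by
(\ref{eq:difference}). So the class of $t(V)$ is the same for all planes $V$.
The only generating subgroup that moves $U_1\oplus U_2$ is $\Sp(U_2\oplus U_3)$.
If $\gamma$ lies in it, then
$$
t(U_1\oplus\gamma U_2) - t(U_1\oplus U_2) \equiv \beta_1(\gamma\w_2-\w_2)
\equiv 0.
$$
This proves the claim, which says that $E\subseteq\im m$.
\end{proof}

Since $2h+1$ is odd and annihilates $E$, the map $m$ induces an isomorphism
$\Lambda^2_0H\otimes\Z/(2h+1)\cong E$, and the reduction of $\Phi$ modulo $2h+1$
is injective on $E$. Together with (\ref{eq:E}), this completes the proof of
Theorem~\ref{thm:bordered}.

\section{Proof of Theorem~\ref{thm:closed}}
\label{sec:closed}

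We keep the notation of Section~\ref{sec:proof}, and again allow $h=1$. The
kernel $\Pi$ of $\G\to\G_g$ is the fundamental group of the unit tangent bundle
of the closed surface. It lies in $T$, and the Johnson homomorphism takes an
element of $\Pi$ with homology class $x\in H$ to $\pm x\wedge\w_H$. So $\Pi\cap
K$ is the inverse image in $\Pi$ of the commutator subgroup of the closed
surface group. It is therefore normally generated in $\G$ by the twist on
$\partial S$ and by $\tau_{\partial B}\tau_{\partial Y}^{-1}$. We have
$$
K_g/N_g(h) = K/N(\Pi\cap K).
$$

The values of $\nu$ on the two normal generators are $g$ times and $2-g$ times
the vector $\big(1,(g-1)/2\big)$. They generate the kernel in $\Z^2$ of
\begin{equation}
\label{eq:delta}
\delta = (g-1)\nu_1 - 2\nu_2.
\end{equation}
The image of $\delta$ is $\gcd(2,g-1)\Z$, and its value on a twist of genus $k$
is $k(g-k)$. So the quotient of $K_g/N_g(h)$ by the image of $[\G,K]$ is cyclic
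of order $h(g-h)/\gcd(2,g-1)$. When $h=1$, this proves the theorem.

Suppose that $h\ge 2$, and set $e = \gcd(2h+1,g+1)$. The image $R$ of $\Pi\cap
K$ in $M$ is generated by $t(H)$ and the elements $r_V = t(V)-t(V^\perp)$, where
$V$ is a plane. We have
$$
\Phi(t(H)) = (2g+1)\w_H \quad\text{and}\quad
\Phi(r_V) = (2g+2)\w_V - (2g-1)\w_H.
$$
Since $r_V-r_{V'}$ lies in $E$, it equals $(g+1)m(\w_V-\w_{V'})$. So $R$
contains $eE$. Conversely, if $m(\eta)\in R$, then $2\eta$ is congruent modulo
$e$ to a multiple of $\w_H$. Since $\tr\eta=0$ and $\tr\w_H = g$ is prime to
$e$, the element $\eta$ is divisible by $e$. Thus $E\cap R = eE$, and the image
of $E$ in $K_g/N_g(h)$ is $\Lambda^2_0H\otimes\Z/e$. Since $\Lambda^2_0H$ has
rank $2g^2-g-1$, the theorem follows.

\section{Proof of Theorem~\ref{thm:rf}}

\subsection{Necessity}

Set $V = \Lambda^3H/H$. We use two known results. The first is due to Hain and
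Matsumoto \cite[Prop.~6.9 and its proof]{hain-matsumoto}, except for its last
assertion. That is the computation by Hain and Reed \cite{hain-reed} of the
boundary coefficients of the Chern class of the biextension line bundle.

\begin{theorem}[Hain--Matsumoto, Hain--Reed]
If $g\ge 4$, there is a central extension
$$
0\to\Z\to\hat{G}\to\Sp(H)\ltimes V\to 1
$$
and a homomorphism $\vartheta:\G_g\to\hat{G}$ with the following properties.
\begin{enumerate}
\item The restriction of the extension to $\Sp(H)$ is $-(8g+4)$ times the
universal central extension.
\item The induced map $\G_g\to\Sp(H)\ltimes V$ lifts the action on $H$, and its
restriction to $T_g$ is twice the Johnson homomorphism.
\item A separating twist of genus $k$ maps to $\pm 4k(g-k)\in\Z$. \qed
\end{enumerate}
\end{theorem}

\begin{theorem}[Deligne \cite{deligne}]
If $g\ge 4$, every finite index subgroup of the universal central extension of
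$\Sp(H)$ contains the subgroup $2\Z$ of the central $\Z$. \qed
\end{theorem}

Together they imply that the central element $16g+8$ of $\hat{G}$ is trivial in
every finite quotient of $\hat{G}$.

Set $q = 4h(g-h)$. Then $\vartheta$ induces a homomorphism
$$
\G_g/N_g(h) \to \hat{G}/q\Z.
$$
Its image has finite index, as the Johnson homomorphism $T_g\to V$ is
surjective. Its kernel is contained in $K_g/N_g(h)$, which is finite by
Theorem~\ref{thm:closed}. Residual finiteness passes to quotients by finite
normal subgroups and to overgroups of finite index. So if $\G_g/N_g(h)$ is
residually finite, then so is $\hat{G}/q\Z$. In that case $q$ divides $16g+8$;
that is, $h(g-h)$ divides $4g+2$.

\subsection{The exceptional cases}

Set $k=g-h\ge h$, and suppose that $hk$ divides $4(h+k)+2$. If $h=1$, then $k$
divides $6$, and if $h=2$, then $k$ divides $5$. Both are excluded when $g\ge
8$. If $h=3$, then $k$ divides $14$, and only $k=7$ works. The case $h=4$ is
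impossible. If $h\ge 5$, then $2hk>4(h+k)+2$, so that $hk = 4(h+k)+2$. This says
that $(h-4)(k-4)=18$. We obtain the four pairs in the theorem.

It remains to show that $\G_g/N_g(h) = \G/N\Pi$ is residually finite for these
pairs. Suppose that $f\in\G$ lies in $J_3$. Then $f\in K$ and $\Phi(f)=0$. By
(\ref{eq:nu}), $\nu(f)$ is a multiple of $(4,-3)$. By (\ref{eq:delta}),
$\delta(f)$ is a multiple of $4g+2$, and therefore of $h(g-h)$. So the class of
$f$ in $M$ is congruent modulo $R$ to an element $m(\eta)$ of $E$. Since
$\Phi(f)=0$, the element $2\eta$ is congruent modulo $e$ to a multiple of
$\w_H$. As in Section~\ref{sec:closed}, $m(\eta)\in eE\subseteq R$. Thus
$J_3\subseteq N\Pi$.

The group $\G/J_3$ acts faithfully on the quotient of $\Z\pi_1(S)$ by the fourth
power of its augmentation ideal, which is free abelian of finite rank. The image
of $N\Pi\subseteq T$ is nilpotent. Every solvable subgroup of $\mathrm{GL}_r(\Z)$
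is closed in the congruence topology \cite[Ch.~4]{segal}. So $N\Pi$ is an
intersection of finite index subgroups of $\G$, which completes the proof.

\begin{thebibliography}{99}

\bibitem{bms}
H.~Bass, J.~Milnor, J.-P.~Serre:
{\em Solution of the congruence subgroup problem for $\mathrm{SL}_n$ $(n\ge 3)$
and $\Sp_{2n}$ $(n\ge 2)$}, Publ.\ Math.\ IHES 33 (1967), 59--137.

\bibitem{ccl}
L.~Chen, W.~Chen, J.~Lanier:
{\em The normal closure of a bounding pair map}, preprint.

\bibitem{cep}
T.~Church, M.~Ershov, A.~Putman:
{\em On finite generation of the Johnson filtrations}, J.\ Eur.\ Math.\ Soc.\ 24
(2022), 2875--2914.

\bibitem{church-putman}
T.~Church, A.~Putman:
{\em Generating the Johnson filtration}, Geom.\ Topol.\ 19 (2015), 2217--2255.

\bibitem{dhs}
F.~Dahmani, M.~Hagen, A.~Sisto:
{\em Dehn filling Dehn twists}, Proc.\ Roy.\ Soc.\ Edinburgh Sect.\ A 151
(2021), 28--51.

\bibitem{deligne}
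P.~Deligne:
{\em Extensions centrales non r\'esiduellement finies de groupes
arithm\'etiques}, C.~R.\ Acad.\ Sci.\ Paris S\'er.\ A 287 (1978), 203--208.

\bibitem{ershov-he}
M.~Ershov, S.~He:
{\em On finiteness properties of the Johnson filtrations}, Duke Math.\ J.\ 167
(2018), 1713--1759.

\bibitem{farb-margalit}
B.~Farb, D.~Margalit:
{\em A Primer on Mapping Class Groups}, Princeton University Press, 2012.

\bibitem{funar}
L.~Funar:
{\em On power subgroups of mapping class groups}, J.\ G\"okova Geom.\ Topol.\ 8
(2014), 14--34.

\bibitem{hain-matsumoto}
R.~Hain, M.~Matsumoto:
{\em Relative pro-$\ell$ completions of mapping class groups}, J.\ Algebra 321
(2009), 3335--3374.

\bibitem{hain-reed}
R.~Hain, D.~Reed:
{\em On the Arakelov geometry of moduli spaces of curves}, J.\ Differential
Geom.\ 67 (2004), 195--228.

\bibitem{johnson:bp}
D.~Johnson:
{\em Homeomorphisms of a surface which act trivially on homology}, Proc.\ Amer.\
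Math.\ Soc.\ 75 (1979), 119--125.

\bibitem{johnson:fg}
D.~Johnson:
{\em The structure of the Torelli group I}, Ann.\ of Math.\ 118 (1983),
423--442.

\bibitem{johnson:kernel}
D.~Johnson:
{\em The structure of the Torelli group II}, Topology 24 (1985), 113--126.

\bibitem{lanier-margalit}
J.~Lanier, D.~Margalit:
{\em Normal generators for mapping class groups are abundant}, Comment.\ Math.\
Helv.\ 97 (2022), 1--59.

\bibitem{morita:casson}
S.~Morita:
{\em Casson's invariant for homology $3$-spheres and characteristic classes of
surface bundles I}, Topology 28 (1989), 305--323.

\bibitem{morita:torelli}
S.~Morita:
{\em On the structure of the Torelli group and the Casson invariant}, Topology
30 (1991), 603--621.

\bibitem{nowak}
P.~Nowak:
{\em Property $(T)$ and nonlinearity of mapping class group quotients},
arXiv:2609.12196.

\bibitem{putman}
A.~Putman:
{\em Small generating sets for the Torelli group}, Geom.\ Topol.\ 16 (2012),
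111--125.

\bibitem{robinson}
D.~Robinson:
{\em A Course in the Theory of Groups}, second edition, Springer, 1996.

\bibitem{segal}
D.~Segal:
{\em Polycyclic Groups}, Cambridge University Press, 1983.

\end{thebibliography}

\end{document}
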